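\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{char}

\title[Large torsion on varieties of small degree]
{Large torsion in the cohomology of projective varieties of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

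\begin{document}
\begin{abstract}
Kweon and Venkatesh conjectured that the torsion primes in the cohomology of a smooth projective variety of fixed dimension are bounded by a polynomial in its degree. We disprove this conjecture over every algebraically closed field. For each integer $m$ prime to the characteristic, we construct a smooth projective sixfold of degree $O((\log m)^{56})$ whose cohomology has an element of order $m$. We also give an explicit upper bound for the torsion of an arbitrary smooth projective variety over a finite field.
\end{abstract}
\maketitle

\section{Introduction}
Let $X\subset\PP^N$ be a smooth projective variety of dimension $n$ and degree $D$ over an algebraically closed field $k$. A prime $\ell\ne\ch k$ is a \emph{torsion prime} of $X$ if some group $H^i(X,\Z_\ell)$ has non-zero torsion. Every prime occurs for some $X$, by the quotient construction of Godeaux and Serre \cite{Se}. A given $X$ has only finitely many torsion primes. In characteristic zero this follows from the comparison with singular cohomology, and in positive characteristic it is a theorem of Gabber \cite{Ga}. See \cite{Or} for uniformity in families.

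Explicit bounds are more recent. Kweon \cite{Kw} bounded the torsion of the N\'eron--Severi group, which governs the case $i=2$, and Gu \cite{Gu} improved this bound over $\C$. For arbitrary $i$, Kweon and Venkatesh \cite[Section~2]{KV} proved that
\begin{equation}\label{eq:KV}
|H^i(X,\Z)_{\tors}|\le 2^{d^{2^{3N^2}}}
\end{equation}
if $X\subset\PP^N_\C$ is defined by forms of degree at most $d$. In fixed dimension this is exponential in a power of the degree. The classical examples have much smaller torsion primes. For instance, the quotient of the Fermat surface of prime degree $\ell\ge5$ by a free linear action of $\Z/\ell$ has $K^2=(\ell-4)^2$. Kweon and Venkatesh proposed that a polynomial bound always holds.

\begin{conjecture}[{\cite[Section~2]{KV}}]
There are polynomials $\psi,\phi\in\Z[x]$ such that every torsion prime of every smooth projective variety $X\subset\PP^N$ of degree $D$ over an algebraically closed field is at most $\psi(D^{\phi(N)})$.
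\end{conjecture}

Our main result shows that torsion primes can be exponentially large.

\begin{maintheorem}\label{thm:1}
There is an absolute constant $c$ with the following property. Let $k$ be an algebraically closed field and $m\ge2$ an integer invertible in $k$. Then there is a smooth projective variety $X\subset\PP^{13}_k$ of dimension $6$ such that
\[
\deg X\le c\,(\log m)^{56}
\]
and $\prod_{\ell\mid m}H^6(X,\Z_\ell)$ contains an element of order $m$.
\end{maintheorem}

Taking $m$ to be a large prime, we see that the conjecture is false over every algebraically closed field, already for $N=13$. We have not optimized the exponent $56$. Together with \eqref{eq:KV}, the theorem shows that the largest torsion prime of complex $n$-folds of degree at most $D$ lies between two exponentials of powers of $D$ when $n\ge6$ (Corollary~\ref{cor:growth}). We do not know whether a polynomial bound holds in dimensions $2\le n\le5$.

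The proof has two steps. A matrix of size $O(\log m)$ with bounded entries can have determinant $m$. We use such a matrix to build a polarized surface of small degree on which the hard Lefschetz theorem fails modulo $m$. This surface has torsion-free cohomology. We then take the fiber product of four copies of a pencil on it, over a surface on which the four fiber classes satisfy a linear relation. The relation turns the failure of hard Lefschetz into a torsion class.

Torsion coming from relations between branch divisors is well known for abelian covers \cite{Ca,PT}, where its prime factors divide the order of the covering group. Torsion on fiber products of elliptic surfaces was studied by Schoen \cite{Sc}. To show that our class is non-zero we pass to a join, following the device used by Deligne for the connectedness theorem \cite{FL}.

The bound \eqref{eq:KV} comes from cell decompositions, so in positive characteristic it applies only to varieties that lift to characteristic zero. Our second result needs no lifting.

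\begin{maintheorem}\label{thm:2}
There is an absolute constant $c$ with the following property. Let $X$ be the base change to $\overline{\F}_q$ of a smooth, geometrically connected projective variety of dimension $n\ge1$ and degree $D$ over $\F_q$. Then
\[
\prod_{\ell\nmid q}\ \prod_{i=0}^{2n}|H^i(X,\Z_\ell)_{\tors}|\le q^{(2nD)^{cn}}.
\]
\end{maintheorem}

The proof is a quantitative form of Gabber's argument \cite{Ga}, which rests on the gcd theorem of Deligne \cite[4.5.1]{D2}. As far as we know, no explicit bound was available in this generality for $3\le i\le 2n-2$. We do not know whether the dependence on $q$ can be removed from a bound of this shape.

Section~\ref{sec:prelim} collects the Lefschetz theorems that we use and a lemma on integer matrices. We construct the surface in Section~\ref{sec:surface} and prove Theorem~\ref{thm:1} in Section~\ref{sec:thm1}. Section~\ref{sec:thm2} contains the proof of Theorem~\ref{thm:2}.

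\section{Preliminaries}\label{sec:prelim}
Varieties are irreducible, cohomology is \'etale cohomology over an algebraically closed field $k$, and $\ell$ is a prime invertible in $k$. We omit Tate twists except where a Frobenius acts. We use the same letter for a line bundle and its first Chern class. A smooth projective $n$-fold can be embedded in $\PP^{2n+1}$ by a general projection, which does not change its degree.

\subsection{Weak Lefschetz theorems}
Let $\mathcal F$ be a bounded constructible complex of $\Z_\ell$-modules on a $k$-scheme $Z$ of finite type. We write $\mathcal F\ge d$ if $\mathcal F\otimes^{\mathbf L}\F_\ell$ lies in ${}^pD^{\ge d}(Z,\F_\ell)$ for the middle perversity. On a smooth curve, this means that the generic stalk of $\mathcal F\otimes^{\mathbf L}\F_\ell$ vanishes in degrees less than $d-1$, and that its local cohomology at each closed point vanishes in degrees less than $d$.

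Suppose that $\mathcal F\ge d$. We use the following facts from \cite[Sections~4.1 and 4.2]{BBD}.
\begin{itemize}
\item[(P1)] If $\mathcal F'\ge d'$, then $\mathcal F\boxtimes\mathcal F'\ge d+d'$.
\item[(P2)] If $f$ is smooth of relative dimension $e$, then $f^*\mathcal F\ge d+e$. If $j$ is an open immersion, then $Rj_*\mathcal F\ge d$.
\item[(P3)] If $Z'\subset Z$ is closed with affine complement, then $\mathcal F|_{Z'}\ge d-1$.
\item[(P4)] If $Z$ is affine, then $H^i_c(Z,\mathcal F)=0$ for $i<d$.
\end{itemize}
The last fact is Artin's vanishing theorem modulo $\ell$, combined with Nakayama's lemma.

\begin{lemma}\label{lem:weak}
Let $W\subset\PP^N$ be closed and $U\subset W$ open. Let $B$ be the intersection of $W$ with $e$ hyperplanes, and suppose that $B\subset U$. If $\mathcal F\ge d$ on $U$, then $H^i(U,\mathcal F)\to H^i(B,\mathcal F|_B)$ is injective for $i\le d-e$.
\end{lemma}
\begin{proof}
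Let $j\colon U\to W$ be the inclusion and put $\mathcal G=Rj_*\mathcal F$. Let $W_a$ be the intersection of $W$ with the first $a$ hyperplanes. By (P2) and (P3) we have $\mathcal G|_{W_a}\ge d-a$. By (P4), the group $H^i_c(W_a\setminus W_{a+1},\mathcal G)$ vanishes for $a<e$ and $i\le d-e$. Hence each restriction $H^i(W_a,\mathcal G)\to H^i(W_{a+1},\mathcal G)$ is injective. Their composite is the map in the statement.
\end{proof}

We also need the usual integral statements. Let $X$ be smooth projective of dimension $n\ge2$ and $Y\subset X$ a smooth ample divisor. Artin's theorem for $X\setminus Y$ and Poincar\'e duality give the following.
\begin{itemize}
\item[(W1)] Restriction induces $H^i(X,\Z_\ell)_{\tors}\cong H^i(Y,\Z_\ell)_{\tors}$ for $i\le n-1$.
\item[(W2)] The Gysin map $H^{n-1}(Y,\Z_\ell)\to H^{n+1}(X,\Z_\ell(1))$ is surjective.
\item[(W3)] The groups $H^i(X,\Z_\ell)_{\tors}$ and $H^{2n+1-i}(X,\Z_\ell)_{\tors}$ have the same order.
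\end{itemize}

\subsection{The Lefschetz operator of a surface}
Let $S$ be a smooth projective surface and $L$ a very ample line bundle on it. By the hard Lefschetz theorem \cite[4.1.1]{D2}, cup product with $L$ is injective on the free module $H^1(S,\Z_\ell)$. It need not stay injective modulo $m$.

\begin{definition}\label{def:deg}
The pair $(S,L)$ is \emph{$m$-degenerate} if the following holds for every prime $\ell\mid m$. The cohomology $H^*(S,\Z_\ell)$ is torsion-free, and there is a class $\xi\in H^1(S,\Z_\ell)$, not divisible by $\ell$, such that $L\xi\in mH^3(S,\Z_\ell)$.
\end{definition}

\subsection{A lemma on integer matrices}
The exponential gain in Theorem~\ref{thm:1} comes from the next lemma. The bound on $M$ does not depend on $a$, and this will let us choose $a$ large enough for ampleness.

\begin{lemma}\label{lem:matrix}
Let $2\le m<2^r$ and $x=(1,2,\dots,2^{r-1})^t$. For every integer $a$ there is a symmetric integer $r\times r$ matrix $M$ such that $|M_{ij}|\le8$ for all $i,j$ and
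\[
(aI+M)\,x\equiv0\pmod m.
\]
\end{lemma}
\begin{proof}
Write $m=\sum_{j=0}^{r-1}d_j2^j$ with $d_j\in\{0,1\}$, and put
\[
R=\begin{pmatrix}
2&-1&&\\
&\ddots&\ddots&\\
&&2&-1\\
d_0&\cdots&d_{r-2}&d_{r-1}
\end{pmatrix}.
\]
Then $Rx=(0,\dots,0,m)^t$. The kernel of the first $r-1$ rows is spanned by $x$, so $R$ is invertible over $\Q$. In each column of $R$ the absolute values of the entries add up to at most $4$.

Choose a symmetric integer matrix $T$ such that all entries of $\Theta=T-a(RR^t)^{-1}$ have absolute value at most $1/2$. Put
\[
M=R^tTR-aI=R^t\Theta R.
\]
The first expression shows that $M$ is integral and symmetric and that $(aI+M)x\equiv0\pmod m$. The second gives $|M_{ij}|\le\frac12\cdot4\cdot4=8$.
\end{proof}

\section{Degenerate surfaces of small degree}\label{sec:surface}
The aim of this section is the following proposition.

\begin{proposition}\label{prop:surface}
For every $m\ge2$ invertible in $k$, there is an $m$-degenerate pair $(S,L)$ with $L^2\le578\,(8\log_2m)^{14}$.
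\end{proposition}

By Bertrand's postulate, applied twice, there is an odd prime $r\ne\ch k$ with $\log_2m<r\le8\log_2m$. We put
\[
a=17r^6,\qquad b=ra=17r^7,
\]
and let $M$ be the matrix given by Lemma~\ref{lem:matrix}. Its indices run from $0$ to $r-1$.

\subsection{A correspondence on a curve}
Let $G$ be the Heisenberg group of order $r^3$. It is generated by elements $u,v$ of order $r$ with $vu=zuv$, where $z$ is central of order $r$. Every finite group with two generators and of order invertible in $k$ is a quotient of the fundamental group of a curve of genus two \cite[XIII, 2.12]{SGA1}. So there is a smooth projective curve $C$ with a free action of $G$ and a quotient of genus two. The genus of $C$ is $g=r^3+1$.

In the group ring $\Z[G]$ put
\[
\nu=\sum_{i=0}^{r-1}z^i,\qquad e=\sum_{i=0}^{r-1}v^i,\qquad E_{ij}=u^ieu^{-j},\qquad
\gamma_\pm=\sum_{i,j}\max\{\pm M_{ij},0\}\,E_{ij},
\]
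and define
\[
\gamma=\gamma_++(\nu-1)\gamma_-=\sum_{\sigma\in G}c_\sigma\sigma.
\]
All $c_\sigma$ are non-negative, and $\kappa=\sum_\sigma c_\sigma$ is at most $8r^4$. The anti-involution $\sigma\mapsto\sigma^{-1}$ fixes the central element $\nu$ and exchanges $E_{ij}$ with $E_{ji}$. Since $M$ is symmetric, it follows that $c_{\sigma^{-1}}=c_\sigma$.

Fix a prime $\ell\mid m$ and put $V=H^1(C,\Z_\ell)$. We let $\sigma\in G$ act on $V$ by $(\sigma^{-1})^*$. This action preserves the cup product $\langle\ ,\ \rangle$.

\begin{lemma}\label{lem:alpha}
There is $\alpha\in V\setminus\ell V$ with $(b+\gamma)\alpha\in mV$.
\end{lemma}
\begin{proof}
Let $V'\subset V$ be the kernel of $\nu$. It is stable under $G$, and it is non-zero because $C/\langle z\rangle$ has genus $r^2+1<g$. Take a common eigenvector $y\in V'\otimes\overline\Q_\ell$ of $z$ and $v$. Then $zy=\zeta y$ for a primitive $r$-th root of unity $\zeta$, and $vy=\zeta^iy$ for some $i$. The vector $u^{-i}y$ is fixed by $v$. Hence the elements of $V'$ fixed by $v$ form a non-zero saturated submodule of $V$. Choose $w\notin\ell V$ in this submodule, and put $w_j=u^jw$.

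We have $ew=rw$. For $j\not\equiv0\pmod r$ we have
\[
eu^jw=\sum_iz^{ij}u^jv^iw=u^j\nu w=0.
\]
Therefore $E_{ij}w_l=r\delta_{jl}w_i$. On $V'$ the element $\gamma$ acts as $\gamma_+-\gamma_-=\sum M_{ij}E_{ij}$. So $\alpha_0=\sum_j2^jw_j$ satisfies
\[
(b+\gamma)\alpha_0=r\sum_i\bigl((aI+M)x\bigr)_i\,w_i\in rmV.
\]
Since $e\alpha_0=rw$, the largest power $\ell^s$ dividing $\alpha_0$ also divides $r$. The element $\alpha=\ell^{-s}\alpha_0$ has the required properties.
\end{proof}

\subsection{The polarization}
Let $S=C\times C$, with projections $p_1,p_2$ and fiber classes $F_1,F_2$. Let $\Gamma_\sigma=\{(y,\sigma y)\}$ be the graph of $\sigma\in G$.

\begin{lemma}\label{lem:ample}
There is a very ample line bundle $L$ on $S$ of class
\[
(b+\kappa)(F_1+F_2)-\sum_\sigma c_\sigma\Gamma_\sigma .
\]
It satisfies $L^2\le2b^2$.
\end{lemma}
\begin{proof}
Let $A$ be a line bundle of degree $2g+1$ on $C$. It is very ample. If $(s_i)$ is a basis of its sections, then the sections $s_i\boxtimes s_j-s_j\boxtimes s_i$ cut out the diagonal $\Delta$ as a scheme. Thus $(A\boxtimes A)(-\Delta)$ is globally generated. Its pull-back $A_\sigma$ under $1\times\sigma^{-1}$ is globally generated and has class $(2g+1)(F_1+F_2)-\Gamma_\sigma$.

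Since $r\ge3$, we have $b-2g\kappa\ge r^7-16r^4\ge2g+1$. So a line bundle $A'$ of degree $b-2g\kappa$ on $C$ is very ample. Hence
\[
L=(A'\boxtimes A')\otimes\bigotimes_\sigma A_\sigma^{\otimes c_\sigma}
\]
is very ample, and it has the stated class. We have $L\cdot F_1=L\cdot F_2=b$, and the Hodge index theorem applied to $L$ and $F_1+F_2$ gives $L^2\le2b^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:surface}]
The pair $(S,L)$ does not depend on $\ell$, and $L^2\le578r^{14}$. The cohomology of $S$ is torsion-free by the K\"unneth formula. Given $\ell\mid m$, take $\alpha$ from Lemma~\ref{lem:alpha} and put $\xi=p_1^*\alpha-p_2^*\alpha$. This class is not divisible by $\ell$.

Every class in $H^1(S,\Z_\ell)$ has the form $\eta=p_1^*\eta_1+p_2^*\eta_2$. We compute
\begin{align*}
(F_1+F_2)\cdot\xi\eta&=\langle\alpha,\eta_1-\eta_2\rangle,\\
\Gamma_\sigma\cdot\xi\eta&=\langle\alpha-\sigma^{-1}\alpha,\ \eta_1+\sigma^{-1}\eta_2\rangle\\
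&=\langle\alpha,\eta_1-\eta_2\rangle-\langle\sigma^{-1}\alpha,\eta_1\rangle+\langle\sigma\alpha,\eta_2\rangle .
\end{align*}
Using $c_{\sigma^{-1}}=c_\sigma$, we obtain
\[
L\cdot\xi\eta=\langle(b+\gamma)\alpha,\ \eta_1-\eta_2\rangle\in m\Z_\ell .
\]
By Poincar\'e duality, $L\xi$ is divisible by $m$.
\end{proof}

\section{Proof of Theorem~\ref{thm:1}}\label{sec:thm1}
Throughout this section $(S,L)$ is an $m$-degenerate pair. We construct a sixfold of degree $O((L^2)^4)$ and then find a class of order $m$ on it.

\subsection{Construction of the sixfold}
By Bertini's theorem, a general pencil in $|L|$ has a smooth member and a reduced finite base locus. Its total space $Y\subset S\times\PP^1$ is the blow-up of $S$ at the $L^2$ base points. The projection $\pi\colon Y\to\PP^1$ has connected fibers, since they are ample curves on $S$. It is smooth over the complement of a finite set $T\subset\PP^1$, and any exceptional curve is a section of $\pi$.

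Put $P=(\PP^1)^4$, and let $h_i$ be the pull-back of $\OO(1)$ from the $i$-th factor. Regard $\PP^7$ as the projective space of pairs $(x,y)$ of $2\times2$ matrices, and define
\[
W=\{\det x=\det y=0\},\qquad U=\{[x:y]\in W\mid x\ne0,\ y\ne0\}.
\]
The variety $W$ is the join of two smooth quadric surfaces. It has dimension $5$ and degree $4$, and $W\setminus U$ is the union of the two quadrics. Each quadric is $\PP^1\times\PP^1$, so $[x:y]\mapsto([x],[y])$ defines a morphism
\[
\varpi\colon U\longrightarrow P.
\]
A point of $U$ is an isomorphism from the line spanned by $x$ to the line spanned by $y$. Thus $\varpi$ is the $\mathbb G_m$-torsor of the line bundle
\[
\lambda=h_1+h_2-h_3-h_4,
\]
and on $U$ the hyperplane class $H$ equals both $h_1+h_2$ and $h_3+h_4$.

Stratify $\PP^1$ by the points of $T$ and their complement. Give $P$ the product stratification and $U$ its inverse image. There are finitely many strata, and they are smooth and locally closed in $\PP^7$. By Bertini's theorem, a general linear subspace of codimension $3$ misses $W\setminus U$, is transversal to every stratum, and meets $W$ in an irreducible surface $B$. So $B$ is a smooth projective quartic surface contained in $U$. We define
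\[
X=B\times_PY^4 .
\]

\begin{lemma}\label{lem:X}
The scheme $X$ is a smooth projective variety of dimension $6$. It has a projective embedding of degree at most $453600\,(L^2)^4$.
\end{lemma}
\begin{proof}
The scheme $\widetilde U=U\times_PY^4$ is a $\mathbb G_m$-torsor over $Y^4$, so it is smooth of dimension $9$. At each point of $\widetilde U$, the image of the differential of $\widetilde U\to U$ contains the tangent space of the stratum through the image point. Hence the three equations of $B$ have independent differentials along $X$. Thus $X$ is smooth of pure dimension $6$. It is connected because $X\to B$ is proper and surjective with connected fibers.

Let $L_i$ be the pull-back of $L$ from the $i$-th factor of $S^4$. Then $X\subset B\times S^4$ is cut out by four equations, of classes $L_i+h_i$. The line bundle $\mathcal H=H+L_1+\dots+L_4$ is very ample on $B\times S^4$. The classes $L_i+h_i$ and $\mathcal H-(L_i+h_i)$ are nef. Therefore
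\[
\mathcal H^6\cdot X=\mathcal H^6\prod_{i=1}^4(L_i+h_i)\le\mathcal H^{10}=\frac{10!}{2^5}\cdot4\,(L^2)^4=453600\,(L^2)^4.\qedhere
\]
\end{proof}

\subsection{The torsion class}
Fix a prime $\ell\mid m$. Let $\xi$ be as in Definition~\ref{def:deg}, and write $L\xi=m\beta$. A section of $\pi$ gives a splitting
\[
R\pi_*\Z_\ell=\Z_\ell\oplus K .
\]
The groups $H^i(\PP^1,K)$ are direct summands of $H^i(Y,\Z_\ell)$, so they are torsion-free. They vanish for $i\le0$, and
\[
H^1(\PP^1,K)=H^1(S,\Z_\ell),\qquad H^3(\PP^1,K)=H^3(S,\Z_\ell).
\]
The class of a fiber of $\pi$ is $L$ minus the sum of the exceptional curves. These curves are rational, so their classes annihilate $H^1(Y,\Z_\ell)$. It follows that cup product with $\OO(1)$, from $H^1(\PP^1,K)$ to $H^3(\PP^1,K)$, is cup product with $L$.

Put $\KK=K\boxtimes K\boxtimes K\boxtimes K$ on $P$.

\begin{lemma}\label{lem:order}
The group $H^6(U,\varpi^*\KK)$ contains a submodule isomorphic to $\Z_\ell/m\Z_\ell$.
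\end{lemma}
\begin{proof}
The K\"unneth formula gives $H^*(P,\KK)=H^*(\PP^1,K)^{\otimes4}$. In particular $H^4(P,\KK)=H^1(S,\Z_\ell)^{\otimes4}$. Consider the Gysin sequence
\[
H^4(P,\KK)\xrightarrow{\ \lambda\ }H^6(P,\KK)\xrightarrow{\ \varpi^*\ }H^6(U,\varpi^*\KK).
\]
The first map is injective, because one of its K\"unneth components is $L\otimes1\otimes1\otimes1$. Define
\[
\tau=\beta\otimes\xi\otimes\xi\otimes\xi+\xi\otimes\beta\otimes\xi\otimes\xi
-\xi\otimes\xi\otimes\beta\otimes\xi-\xi\otimes\xi\otimes\xi\otimes\beta .
\]
Then $\lambda\,\xi^{\otimes4}=m\tau$, so $m$ kills $\varpi^*\tau$. Conversely, suppose that $d\in\Z_\ell$ kills $\varpi^*\tau$. Then $d\tau=\lambda\omega$ for some $\omega$, and the injectivity of $\lambda$ gives $d\,\xi^{\otimes4}=m\omega$. Since $\xi^{\otimes4}$ is not divisible by $\ell$, we conclude that $d\in m\Z_\ell$.
\end{proof}

\begin{lemma}\label{lem:inject}
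The restriction map $H^6(U,\varpi^*\KK)\to H^6(B,\varpi^*\KK|_B)$ is injective.
\end{lemma}
\begin{proof}
We first check that $K\ge2$. The generic stalk of $K\otimes^{\mathbf L}\F_\ell$ is the reduced cohomology of a connected curve, which vanishes in degrees less than $1$. For a closed point $t$, the group $H^i_t(\PP^1,K\otimes^{\mathbf L}\F_\ell)$ is a direct summand of $H^i_{\pi^{-1}(t)}(Y,\F_\ell)$. The latter vanishes for $i<2$ by purity, since $Y$ is smooth and $\pi^{-1}(t)$ has codimension one.

Now (P1) gives $\KK\ge8$, and (P2) gives $\varpi^*\KK\ge9$. We apply Lemma~\ref{lem:weak} with $d=9$ and $e=3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Take $(S,L)$ from Proposition~\ref{prop:surface}, and construct $X$ as above. By Lemma~\ref{lem:X} and a general projection, $X$ embeds in $\PP^{13}$ with degree at most $453600\cdot578^4\,(8\log_2m)^{56}$.

Let $f\colon X\to B$ be the projection, and let $\ell\mid m$. By proper base change and the K\"unneth formula, $Rf_*\Z_\ell$ is the pull-back of $(R\pi_*\Z_\ell)^{\boxtimes4}$ to $B$. Hence $H^6(B,\varpi^*\KK|_B)$ is a direct summand of $H^6(X,\Z_\ell)$. By Lemmas~\ref{lem:order} and \ref{lem:inject}, it contains $\Z_\ell/m\Z_\ell$. Since $X$ does not depend on $\ell$, the theorem follows.
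\end{proof}

\subsection{The largest torsion prime}
Let $\ell_n(D)$ be the largest torsion prime of a smooth complex projective variety of dimension $n$ and degree at most $D$.

\begin{corollary}\label{cor:growth}
For each $n\ge6$ there are constants $c_n,C_n>0$ such that, for all large $D$,
\[
\exp\bigl(c_nD^{1/56}\bigr)\le\ell_n(D)\le\exp\bigl(D^{C_n}\bigr).
\]
\end{corollary}
\begin{proof}
For the lower bound, apply Theorem~\ref{thm:1} to a prime $m$ and take the product with $\PP^{n-6}$. The Segre embedding multiplies the degree by $\binom n6$, and Bertrand's postulate supplies a prime $m$ of the required size. For the upper bound, embed the variety in $\PP^{2n+1}$. As a set it is the intersection of the cones over it of dimension $2n$, which are hypersurfaces of degree at most $D$. So \eqref{eq:KV} applies with $d=D$.
\end{proof}

\section{Proof of Theorem~\ref{thm:2}}\label{sec:thm2}
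In this section $X$ is as in Theorem~\ref{thm:2}, and $L$ is its hyperplane class. All implied constants are absolute. We assume $n\ge2$, since curves have no torsion. Define the finite group
\[
R_\ell(X)=H^{n+1}(X,\Z_\ell(1))_{\tors}\big/\,2L\cdot H^{n-1}(X,\Z_\ell)_{\tors}.
\]
The main step is to bound its order by a resultant of Frobenius polynomials.

\begin{proposition}\label{prop:R}
We have $\prod_{\ell\nmid q}|R_\ell(X)|\le q^{(2nD)^{O(n)}}$.
\end{proposition}

It is enough to prove this for even $n$. Indeed, let $n$ be odd and let $A$ be a plane elliptic curve over $\F_q$. The product $X\times A$ has even dimension and Segre degree $3(n+1)D$. Its hyperplane class respects the K\"unneth summand $H^*(X,\Z_\ell)\otimes H^1(A,\Z_\ell)$ and the complementary summand, and it acts on the former as $L\otimes1$. So $R_\ell(X)\otimes H^1(A,\Z_\ell)$ is a direct summand of $R_\ell(X\times A)$. We therefore assume that $n$ is even until the proposition is proved.

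\subsection{Choice of a pencil}
Katz \cite[Theorem~3]{Ka} proved that the sum of the $\ell$-adic Betti numbers of a subscheme of $\PP^N$ defined by $e$ forms of degree at most $d$ is at most $9\cdot2^e(ed+3)^{N+1}$. A smooth $n$-fold of degree $D$ in $\PP^{2n+1}$ is the common zero set of $2n+2$ forms of degree $D$. Hence its Betti numbers are at most $(2nD)^{O(n)}$. The same bound holds for its smooth intersections with one or two quadrics.

Embed $X$ by quadrics. Since $n$ is even, the following facts hold in every characteristic; see \cite[XVII and XVIII]{SGA7}, \cite[Section~5]{D1} and \cite[4.3.9 and 4.4.1]{D2}.
\begin{itemize}
\item[(L1)] The dual variety is a hypersurface, say of degree $s$. Every line that meets it transversally at smooth points defines a Lefschetz pencil $(Y_t)$. The set $T\subset\PP^1$ of parameters of singular members has $s$ elements.
\item[(L2)] For $t\notin T$, the kernel $E_t$ of the Gysin map $H^{n-1}(Y_t,\Q_\ell)\to H^{n+1}(X,\Q_\ell(1))$ is spanned by $s$ vanishing cycles. The cup product on $E_t$ is non-degenerate and alternating.
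\item[(L3)] The spaces $E_t$ form a tamely ramified lisse sheaf on $\PP^1\setminus T$, whose geometric monodromy group is Zariski dense in $\Sp(E_t)$.
\end{itemize}
Let $\rho=\dim E_t=b_{n-1}(Y_t)-b_{n+1}(X)$. If $Z$ is the base locus of the pencil, then $\chi(X)+\chi(Z)=2\chi(Y_t)+s$. Consequently
\begin{equation}\label{eq:s}
\rho\le s\le(2nD)^{O(n)}.
\end{equation}

Let $Q$ be the least power of $q$ such that
\begin{equation}\label{eq:Q}
Q>2\bigl(s(\rho+1)2^\rho\bigr)^2 .
\end{equation}
A line spanned by two vectors is transversal as in (L1) when the discriminant of the restricted equation is non-zero. This discriminant is a non-zero polynomial of degree at most $2s^2<Q$ in the two vectors. So we can choose the pencil over $\F_Q$.

Let $\mathcal T$ be the set of $\F_Q$-points of $\PP^1\setminus T$, and let $F$ denote the geometric Frobenius over $\F_Q$. For $t\in\mathcal T$ put
\[
P_t(x)=\det(x-F\mid E_t)=\frac{\det(x-F\mid H^{n-1}(Y_t,\Q_\ell))}{\det(x-F\mid H^{n+1}(X,\Q_\ell(1)))}.
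\]
By \cite[1.6]{D1}, this polynomial lies in $\Z[x]$ and is independent of $\ell$, and its complex roots have absolute value $Q^{(n-1)/2}$.

\subsection{Frobenius polynomials}
The first claim relates the polynomials $P_t$ to torsion.

\begin{claim}\label{clm:lattice}
For each $t\in\mathcal T$ there are an $F$-stable $\Z_\ell$-lattice $\Lambda_t\subset E_t$ and an $F$-equivariant surjection $\Lambda_t\to R_\ell(X)$. In particular, $P_t(F)$ kills $R_\ell(X)$.
\end{claim}
\begin{proof}
Let $M_t\subset H^{n-1}(Y_t,\Z_\ell)$ be the inverse image of $H^{n+1}(X,\Z_\ell(1))_{\tors}$ under the Gysin map. By (W2) it maps onto this torsion group, and $\Lambda_t=M_t/(M_t)_{\tors}$ is a lattice in $E_t$. By (W1), the torsion of $M_t$ is the restriction of $H^{n-1}(X,\Z_\ell)_{\tors}$. Since $Y_t$ has class $2L$, its Gysin image is $2L\cdot H^{n-1}(X,\Z_\ell)_{\tors}$. This gives the surjection. The last assertion follows from the Cayley--Hamilton theorem.
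\end{proof}

The second claim is an effective case of the gcd theorem.

\begin{claim}\label{clm:gcd}
For every $\omega\in\C$ with $|\omega|=Q^{(n-1)/2}$ there is $t\in\mathcal T$ with $P_t(\omega)\ne0$.
\end{claim}
\begin{proof}
Fix $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. Put $\theta_t=Q^{-(n-1)/2}F|_{E_t}$. These are the Frobenius elements of a constant twist of the sheaf in (L3). The twist is pure of weight zero, and its arithmetic monodromy group lies in $\Sp=\Sp_\rho$.

An algebraic representation $V$ of $\Sp$ then defines a tame lisse sheaf of weight zero on $\PP^1\setminus T$. Its $H^0_c$ vanishes. Its $H^2_c$ has dimension $\dim V^{\Sp}$, and $F$ acts on it by $Q$. By the Grothendieck--Ogg--Shafarevich formula, its $H^1_c$ has dimension $(s-2)\dim V+\dim V^{\Sp}\le s\dim V$. The trace formula and \cite[3.3.1]{D2} give
\begin{equation}\label{eq:equi}
\Bigl|\sum_{t\in\mathcal T}\tr(\theta_t\mid V)-Q\dim V^{\Sp}\Bigr|\le s\sqrt Q\,\dim V .
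\end{equation}

Let $E$ be the standard representation, and put $y=Q^{(n-1)/2}/\omega$, so that $|y|=1$. We have
\[
\det(1-y\theta_t)\,(1+y\tr\theta_t)=\sum_{j=0}^{\rho}(-y)^j\bigl(\tr(\theta_t\mid\wedge^jE)+y\tr(\theta_t\mid\wedge^jE\otimes E)\bigr).
\]
The representations on the right have total dimension $(\rho+1)2^\rho$. For $0\le j\le\rho$, the space of invariants of $\wedge^jE$ has dimension $1$ if $j$ is even and $0$ if $j$ is odd. For $\wedge^jE\otimes E$ the two cases are interchanged. When we sum over $t$ and apply \eqref{eq:equi}, the main terms therefore add up to
\[
Q\bigl((1+y^2+\dots+y^\rho)-(y^2+\dots+y^\rho)\bigr)=Q .
\]
The error is at most $s(\rho+1)2^\rho\sqrt Q$, which is less than $Q$ by \eqref{eq:Q}. So $\det(1-y\theta_t)\ne0$ for some $t$, and then $P_t(\omega)\ne0$.
\end{proof}

\subsection{Resultants and the proof of Theorem~\ref{thm:2}}
We now combine the two claims.

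\begin{proof}[Proof of Proposition~\ref{prop:R}]
By Claim~\ref{clm:gcd}, the set $\mathcal T$ is non-empty. If $\rho=0$, then $R_\ell(X)=0$ by Claim~\ref{clm:lattice}, so assume $\rho\ge2$.

Fix $t_0\in\mathcal T$, and let $\omega_1,\dots,\omega_\rho$ be the roots of $P_{t_0}$. Choose $t_i\in\mathcal T$ with $P_{t_i}(\omega_i)\ne0$. The expression $\prod_i\sum_ja_jP_{t_j}(\omega_i)$ is a non-zero polynomial of degree $\rho$ in $a_1,\dots,a_\rho$. So it does not vanish at some point with $a_j\in\{0,\dots,\rho\}$. For this point put
\[
f=\sum_{j=1}^\rho a_jP_{t_j}\in\Z[x],\qquad\delta=\prod_{i=1}^\rho f(\omega_i).
\]
Then $\delta$ is the resultant of $P_{t_0}$ and $f$. It is a non-zero integer that does not depend on $\ell$.

By Claim~\ref{clm:lattice}, the operator $f(F)$ kills $R_\ell(X)$. Hence $R_\ell(X)$ is a quotient of $\Lambda_{t_0}/f(F)\Lambda_{t_0}$. The order of this group is the $\ell$-part of $\det(f(F)\mid E_{t_0})=\delta$. Using \eqref{eq:Q}, we obtain
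\[
\prod_{\ell\nmid q}|R_\ell(X)|\le|\delta|\le\bigl(\rho^2\,2^\rho\,Q^{\rho(n-1)/2}\bigr)^\rho\le Q^{n\rho^2/2}.
\]
Finally $\log Q\le\log q+O(s)$, and the proposition follows from \eqref{eq:s}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
Ballico \cite{Ba} proved that a smooth $n$-fold of degree $D$ has a transversal hyperplane defined over any finite field of the same characteristic with at least $D(D-1)^n$ elements. So there is a power $q'\le qD^{n+1}$ of $q$ and a chain of smooth linear sections
\[
X=X_n\supset X_{n-1}\supset\dots\supset X_2,\qquad\dim X_j=j,
\]
defined over $\F_{q'}$.

Put $t^i=|H^i(X,\Z_\ell)_{\tors}|$. We have $t^0=t^1=1$. For $2\le j\le n$, the statements (W1) and (W3) give
\[
t^j=|H^j(X_j,\Z_\ell)_{\tors}|=|H^{j+1}(X_j,\Z_\ell)_{\tors}|\le|R_\ell(X_j)|\cdot t^{j-1}.
\]
By (W3) for $X$, it follows that $t^i\le\prod_{j=2}^n|R_\ell(X_j)|$ for every $i$. Take the product over all $i$ and all $\ell\nmid q$, and apply Proposition~\ref{prop:R} to each $X_j$ over $\F_{q'}$. Since $\log q'\le\log q+(n+1)\log D$, we obtain the bound of the theorem.
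\end{proof}

\end{document}
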